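\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Cm}{\mathcal{C}}
\newcommand{\Ca}{\overline{\mathcal{C}}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[Renormalized solutions with measure vorticity]{Renormalized Solutions of the 2D Euler Equations with Measure Vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the vanishing viscosity limit in the plane when the initial vorticity is a point vortex plus an arbitrary function in $L^1\cap L^p$, $1\le p<\infty$. We prove that, for all times, the vortex remains a point vortex and the rest of the vorticity converges strongly to a renormalized solution. For $p>2$ the same holds for finitely many vortices, as long as they stay apart. For an arbitrary finite measure we show that renormalization can fail only on the purely unrectifiable part of the limiting vorticity.
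\end{abstract}

\maketitle

\section{Introduction}
The vorticity $\om$ and the velocity $u$ of an ideal incompressible fluid in the plane obey the Euler equations
\begin{equation}\label{eq:E}
\partial_t\om+u\cdot\nabla\om=0,\qquad u=K\star\om,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2}.
\end{equation}
We are interested in the solutions that arise as limits, for $\nu\to0$, of solutions of the Navier-Stokes equations
\begin{equation}\label{eq:NS}
\partial_t\om^\nu+u^\nu\cdot\nabla\om^\nu=\nu\Delta\om^\nu,\qquad u^\nu=K\star\om^\nu,\qquad \om^\nu|_{t=0}=\om^\nu_0 .
\end{equation}

Answering a question of \cite{LMN}, Crippa and Spirito \cite{CS} proved that for compactly supported data in $L^p$, $1<p<2$, these limits are renormalized in the sense of DiPerna and Lions \cite{DPL}. The case $p=1$ was settled in \cite{CNSS}. Strong convergence of the vorticity was then obtained in \cite{CDE} for bounded data, in \cite{NSW} for $p>1$ and in \cite{CCS} for $p\ge1$. On the torus, every weak solution with $p\ge3/2$ is now known to be renormalized \cite{CoS}. On the other hand, there are weak solutions with integrable vorticity that are not renormalized \cite{Li}.

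All these positive results require the vorticity to be a function. The problem \eqref{eq:NS}, however, is well posed in the space $\M$ of finite measures, and this paper extends the theory to that space. We fix $1\le p<\infty$ and a sequence $\nu\to0$, and we consider data
\begin{equation}\label{eq:data}
\om_0^\nu=f_0^\nu+\mu_0^\nu,\qquad f_0^\nu\to f_0\ \text{ in }L^1\cap L^p(\R^2),\qquad \mu_0^\nu\wto\mu_0\ \text{ weakly* in }\M .
\end{equation}
Then $\om^\nu=f^\nu+\mu^\nu$, where the two terms solve the linear advection-diffusion equation with velocity $u^\nu$ and data $f_0^\nu$, $\mu_0^\nu$. By Lemma \ref{lem:comp}, along a subsequence,
\[
f^\nu_t\wto f_t,\quad \mu^\nu_t\wto\mu_t\quad\text{for all }t\ge0,\qquad u^\nu\to u=K\star\om,\quad \om=f+\mu .
\]
We call any such pair $(f,\mu)$ a \emph{vanishing viscosity limit}. For measures, \eqref{eq:E} is understood in the symmetrized form of Delort and Schochet \cite{D,S}:
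\begin{equation}\label{eq:sym}
\la\om_t-\om_0,\phi\ra=\int_0^t\!\!\iint H_\phi(x,y)\,d\om_s(x)\,d\om_s(y)\,ds\qquad\text{for all }\phi\in C_c^\infty(\R^2),
\end{equation}
where $H_\phi(x,y)=\frac12K(x-y)\cdot(\nabla\phi(x)-\nabla\phi(y))$ for $x\ne y$, and $H_\phi(x,x)=0$. Our main result concerns point vortices.

\begin{theorem}\label{teo:main}
In \eqref{eq:data} let $\mu_0^\nu=\sum_{i=1}^na_i\delta_{z_i^0}$, with $a_i\in\R\setminus\{0\}$ and distinct points $z_i^0$. Assume that
\[
\text{either}\quad n=1\ \text{ and }\ 1\le p<\infty,\qquad\text{or}\quad n\ge2\ \text{ and }\ 2<p<\infty .
\]
For every vanishing viscosity limit $(f,\mu)$ there are $T^*\in(0,\infty]$ and continuous curves $z_i:[0,T^*)\to\R^2$, distinct at each time, with the following properties.
\begin{enumerate}
\item $\mu_t=\sum_ia_i\delta_{z_i(t)}$ for $t<T^*$. If $n=1$, then $T^*=\infty$. If $T^*<\infty$, then
\[
\liminf_{t\uparrow T^*}\,\min_{i\ne j}|z_i(t)-z_j(t)|=0.
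\]
\item For every $T<T^*$,
\[
f^\nu\to f\quad\text{strongly in }C([0,T];L^1\cap L^p(\R^2)),
\]
and $f$ is a renormalized solution of
\[
\partial_tf+\Big(K\star f+\sum_ia_iK(\cdot-z_i(t))\Big)\cdot\nabla f=0,\qquad f|_{t=0}=f_0 .
\]
\item The vorticity $\om=f+\mu$ satisfies \eqref{eq:sym} for $t<T^*$. If $p>2$, the curves are $C^1$ and
\begin{equation}\label{eq:ode}
\dot z_i=(K\star f_t)(z_i)+\sum_{j\ne i}a_jK(z_i-z_j).
\end{equation}
\end{enumerate}
\end{theorem}

For $p>2$ the limit equations are the vortex-wave system of Marchioro and Pulvirenti \cite{MP}. Weak and Lagrangian solutions of this system were studied in that range in \cite{LMiN,CLMN}. The inviscid limit with Dirac data was established by Gallay \cite{G} for $f_0=0$. For one vortex and a smooth background vanishing near the vortex, it was established by Nguyen and Nguyen \cite{NN} for short times and by Trinh T. Nguyen \cite{TN} for all times. Those works give rates and the Lamb-Oseen profile of the core, which we do not obtain. In Theorem \ref{teo:main}, however, the background need not be smooth, bounded or compactly supported, and it may be singular at the vortex itself. For $p\le 2$ even the right-hand side of \eqref{eq:ode} may be undefined. We work with subsequences because uniqueness for \eqref{eq:E} fails in $L^1\cap L^p$, see \cite{HQSZ}.

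Our second result holds for arbitrary measures. In Definition \ref{def:pu} we single out the \emph{purely unrectifiable part} $\sigma^u$ of a measure $\sigma$. It vanishes for $L^1$ functions, for vortex sheets on countably many rectifiable curves, for the curl of a $BV_{loc}$ field, and for sums of these. We say that \emph{no cancellation occurs} on $[0,T)$ if
\begin{equation}\label{eq:H}
\begin{gathered}
|\mu_t^\nu|\wto|\mu_t|\text{ for all }t<T,\text{ and each point of }\R^2\times[0,T)\\
\text{has a neighbourhood in which }\mu\ge0\text{ or in which }\mu\le0 .
\end{gathered}
\end{equation}
This is automatic if $\mu_0^\nu\ge0$.

\begin{theorem}\label{teo:gen}
Let $(f,\mu)$ be a vanishing viscosity limit with data \eqref{eq:data}, and let $T>0$. Let $\Sigma_t$ be the non-atomic part of $|\om_t^u|$ if \eqref{eq:H} holds, and let $\Sigma_t=|\om_t^u|$ otherwise.
\begin{enumerate}
\item If $f_0\in L^\infty$ and $\beta\in C^1(\R)$ is Lipschitz, then $\partial_t\beta(f)+\dive(u\beta(f))=D_t\,dt$, where the measures $D_t$ satisfy, with an absolute constant $C_0$,
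\[
|D_t|\le C_0\|\beta'\|_\infty\|f_0\|_\infty\,\Sigma_t\qquad\text{for a.e. }t\in(0,T).
\]
\item If $\Sigma_t=0$ for a.e. $t\in(0,T)$, then $f$ is a renormalized solution of $\partial_tf+u\cdot\nabla f=0$ with datum $f_0$, and $f^\nu\to f$ strongly in $C([0,T];L^1\cap L^p(\R^2))$.
\item If \eqref{eq:H} holds, then $\om$ satisfies \eqref{eq:sym} for $t\le T$.
\end{enumerate}
\end{theorem}

For $\mu_0^\nu=0$, part (2) gives back renormalization and strong convergence as in \cite{CS,CNSS,CCS}. For $\mu_0^\nu\ge0$, part (3) shows that the weak vorticity formulation holds without Delort's finite energy assumption: the diagonal defect measure of Poupaud \cite{P} vanishes even in the presence of atoms.

The duality proof of \cite{CS} rests on uniqueness for the linear transport equation with velocity $u$. Uniqueness is known when the curl is integrable \cite{BC,CNSS} and for $BV$ fields \cite{A}; see also \cite{N} for singular integrals of $BV$ fields. The case in which the curl is a measure was raised as a problem in \cite{DL}. We prove that the commutator, averaged over dyadic scales, is bounded in $L^1$ by the mass of the curl. Averages of this kind were used for Sobolev fields in \cite{BJ,HS}. We then remove the rectifiable part with anisotropic kernels, an idea of Bouchut \cite{B} and Ambrosio \cite{A}. Atoms are removed by a parabolic blow-up combined with radial cut-offs; the latter appear in \cite{LM} for vortices moving on Lipschitz paths.

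To deduce Theorem \ref{teo:main} we must show that a vortex is not torn apart by a background with unbounded strain. As in Turkington's work on inviscid vortices \cite{T}, we use the logarithmically large energy of the core. Here the energy is initially infinite, and an infinite amount of it is dissipated. We control this loss by the sharp smoothing argument of Carlen and Loss \cite{CL} together with the stability of the logarithmic Sobolev inequality \cite{DEFFL}.

Two questions are left open. We do not know whether $D_t$ vanishes for all measure data, nor whether Theorem \ref{teo:main} holds for $n\ge2$ and $p\le2$.

\section{Preliminaries}
We write $\|\cdot\|_q$ for the norm of $L^q(\R^2)$, $\|\sigma\|$ for the total variation of $\sigma\in\M$, and $\la\sigma,\phi\ra=\int\phi\,d\sigma$. Weak* convergence in $\M$ is tested against the space $C_0(\R^2)$ of continuous functions vanishing at infinity. A subscript $t$ denotes evaluation at time $t$. We fix a radial, radially nonincreasing $\chi\in C_c^\infty(B_1)$ with $\chi=1$ on $B_{1/2}$, and we set $\chi_r=\chi(\cdot/r)$. We shall use the elementary bound
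\begin{equation}\label{eq:Kinf}
\big\||K|\star h\big\|_\infty\le C\|h\|_1^{1/2}\|h\|_\infty^{1/2}.
\end{equation}

Let $\N$ be the space of finite $\R^2$-valued measures $S$ with $\dive S\in\M$. The use of this space to describe tangent directions of a measure goes back to \cite{AM}.

\begin{definition}\label{def:pu}
The purely unrectifiable part of $\sigma\in\M$ is the term $\sigma^u$ in the unique decomposition $\sigma=\sigma^r+\sigma^u$ such that $\sigma^r\ll\sum_j|S_j|$ for some sequence $S_j\in\N$, and $\sigma^u\perp|S|$ for all $S\in\N$.
\end{definition}

The decomposition is obtained by choosing a sequence that maximizes $\|\sigma^r\|$. For the examples in the introduction, take respectively $S=e^{-|x|^2}e_1\,dx$, the unit tangent times the length measure of a simple rectifiable arc, and $S=\nabla^\perp v$ with $v\in BV$.

\subsection{Renormalized solutions of transport equations}
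\begin{definition}
Let $b\in L^1(0,T;L^1_{loc})$ be divergence-free. We call a measurable function $f$ a renormalized solution of $\partial_tf+b\cdot\nabla f=0$ with datum $f_0$ if, for all $\beta\in C^1(\R)\cap L^\infty(\R)$, the function $\beta(f)$ solves $\partial_t\beta(f)+\dive(b\beta(f))=0$ in distributions with datum $\beta(f_0)$.
\end{definition}

A \emph{mollifier} is a function $0\le\eta\in C_c^\infty(\R^2)$ with integral one. Put $\eta_j=4^j\eta(2^j\cdot)$ for $j\in\mathbb Z$. For a divergence-free $b\in L^1_{loc}(\R^2)$ and $\theta\in L^\infty(\R^2)$, define the commutators and their averages by
\[
\Cm_j^\eta[b,\theta](x)=\int(b(x)-b(y))\cdot\nabla\eta_j(x-y)\,\theta(y)\,dy,\qquad
\Ca_N^\eta=\frac1N\sum_{j=1}^N\Cm^\eta_j .
\]

\begin{lemma}[{\cite[Lemma II.1]{DPL}}]\label{lem:DPL}
If $U$ is open and $b\in W^{1,1}_{loc}(U)$, then $\Cm_j^\eta[b,\theta]\to0$ in $L^1_{loc}(U)$ as $j\to\infty$. Consequently $\Ca_N^\eta[b,\theta]\to0$ in $L^1_{loc}(U)$.
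\end{lemma}

\subsection{Vanishing viscosity limit}
The following facts are collected in \cite[Theorem 1.2 and Sections 2.1 and 3]{GG}. The last bound in \eqref{eq:P} is Nash's estimate, see \cite{CL}.

\begin{theorem}
For $\nu>0$ and $\om_0^\nu\in\M$, problem \eqref{eq:NS} has a unique solution in $C((0,\infty);L^1\cap L^\infty)$ that is bounded in $L^1$ and attains the datum weakly*. It is smooth for $t>0$. The operator $\partial_t+u^\nu\cdot\nabla-\nu\Delta$ has a fundamental solution $\Gamma^\nu(x,t;y)>0$ starting from time $0$. This kernel has integral one in $x$ and in $y$, and it obeys a Gaussian upper bound with constants depending on $\nu$. Setting $P_t^\nu\sigma=\int\Gamma^\nu(\cdot,t;y)\,d\sigma(y)$, we have $\om^\nu_t=P^\nu_t\om_0^\nu$ and, with an absolute constant $C$,
\begin{equation}\label{eq:P}
\|P^\nu_th\|_q\le\|h\|_q\quad(1\le q\le\infty),\qquad\|P^\nu_t\sigma\|_1\le\|\sigma\|,\qquad\|P_t^\nu\sigma\|_\infty\le\frac{C\|\sigma\|}{\nu t}.
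\end{equation}
\end{theorem}

Thus $f_t^\nu=P^\nu_tf_0^\nu$ and $\mu^\nu_t=P_t^\nu\mu_0^\nu$. From now on $\nu\le1$, and constants may depend on the data but not on $\nu$. Since $K$ is odd, every $\phi\in C^2_b(\R^2)$ satisfies
\begin{equation}\label{eq:weak}
\frac d{dt}\la\om^\nu_t,\phi\ra=\iint H_\phi\,\om^\nu_t(x)\om^\nu_t(y)\,dx\,dy+\nu\la\om_t^\nu,\Delta\phi\ra .
\end{equation}
As $|H_\phi|\le C\|\nabla^2\phi\|_\infty$, it follows that
\begin{equation}\label{eq:lip}
|\la\om_t^\nu-\om_s^\nu,\phi\ra|\le C\|\nabla^2\phi\|_\infty|t-s|\qquad\text{for all }s,t\ge0 .
\end{equation}

Let $f_0^k=\max\{-k,\min\{f_0,k\}\}$ and $\theta^{\nu,k}_t=P^\nu_tf_0^k$ for $k\in\mathbb N$. By \eqref{eq:P},
\begin{equation}\label{eq:trunc}
\|\theta_t^{\nu,k}\|_\infty\le\|f_0^k\|_\infty,\qquad\|f_t^\nu-\theta_t^{\nu,k}\|_q\le\|f_0^\nu-f_0^k\|_q\quad(q=1,p).
\end{equation}
Hence the functions $f^\nu_t$ are equi-integrable. In particular, for every $w\in C_0(\R^2)$,
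\begin{equation}\label{eq:small}
\lim_{r\to0}\ \sup_{\nu,t,x_0}\int\Big|w\Big(\frac{x-x_0}r\Big)\Big|\,|f_t^\nu(x)|\,dx=0 .
\end{equation}
Also $\nu t\|f^\nu_t\|_\infty\le\nu tk+C\|f_0^\nu-f_0^k\|_1$, so that
\begin{equation}\label{eq:small2}
\lim_{\nu\to0}\ \sup_{0<t\le1}\nu t\|f_t^\nu\|_\infty=0 .
\end{equation}

\begin{lemma}\label{lem:comp}
Along a subsequence, and locally uniformly in $t\ge0$, we have $\mu^\nu_t\wto\mu_t$ weakly* in $\M$, $f^\nu_t\wto f_t$ weakly in $L^1$ and in $L^p$, $\theta_t^{\nu,k}\wto\theta^k_t$ weakly in $L^2$ for each $k$, and $u^\nu_t\to u_t=K\star\om_t$ in $L^q_{loc}$ for $q<2$, where $\om=f+\mu$. The limits are continuous in time for these topologies. Each $\theta^k$ solves $\partial_t\theta^k+\dive(u\theta^k)=0$ with datum $f_0^k$. For fixed $k$ and $T$, the family $\{\theta^{\nu,k}_t\}_{\nu,\,t\le T}$ is tight in $L^1$. Finally, $\mu_t(\R^2)=\mu_0(\R^2)$.
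\end{lemma}

\begin{proof}
The Arzel\`a-Ascoli theorem and \eqref{eq:lip} give $\om^\nu_t\wto\om_t$. Write $K=\chi_\eps K+(1-\chi_\eps)K$. The first term is small in $L^q$, and the second is Lipschitz and vanishes at infinity. This gives the convergence of $u^\nu$.

By \eqref{eq:Kinf}, $\int|u^\nu_t|\,P^\nu_t|f_0^k|\,dx\le C_k$, and $|\theta^{\nu,k}_t|\le P^\nu_t|f_0^k|$. So $\theta^{\nu,k}$ is equicontinuous in time as a distribution, and a diagonal subsequence converges to a solution $\theta^k$. The same bound gives
\[
\frac d{dt}\int(1-\chi_R)P^\nu_t|f_0^k|\,dx\le \frac{C_k}R\qquad(R\ge1),
\]
which proves tightness. By \eqref{eq:trunc}, $f^\nu$ converges as stated, and $\int f_t=\int f_0$. Hence $\mu^\nu=\om^\nu-f^\nu$ converges too. Using \eqref{eq:lip} with $\phi=\chi_R$ and letting $\nu\to0$ and $R\to\infty$, we find $\om_t(\R^2)=\om_0(\R^2)$. The last claim follows.
\end{proof}

The bounds \eqref{eq:trunc} and \eqref{eq:small} pass to the limit, and so does \eqref{eq:lip} for compactly supported $\phi$.

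We shall also need the stability of the logarithmic Sobolev inequality. For $\alpha>0$ let $h_\alpha(x)=\alpha^{-1/2}e^{-\pi|x|^2/(2\alpha)}$.

\begin{theorem}[\cite{DEFFL}]\label{teo:LS}
There is $c>0$ such that, for all $\alpha>0$ and all $0\le h\in H^1(\R^2)$ with $|x|h\in L^2$ and $\|h\|_2=1$,
\[
\mathcal D_\alpha(h):=\frac\alpha\pi\int|\nabla h|^2-\int h^2\log h^2-2-\log\alpha\ \ge\ c\inf_{y\in\R^2}\|h-h_\alpha(\cdot-y)\|_2^2 .
\]
\end{theorem}

This is the Euclidean form of the result of \cite{DEFFL}, rescaled from $\alpha=1$. There the infimum also runs over multiples of the Gaussian. Normalizing the multiple changes $c$ by at most a factor of $4$.

\section{Proof of Theorem \ref{teo:gen}}
The proof has seven steps. The first three are linear and use only that $u=K\star\om$ with $\om$ bounded in $\M$.

\medskip\noindent\emph{Step 1. An averaged commutator estimate.}\smallskip

For $h\in C_c^\infty(\R^2)$ let
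\[
b_k=\nabla^\perp[h(2^k\cdot)],\qquad K^h=\sum_{k\ge0}b_k .
\]
The series converges in $L^1$. Its sum is divergence-free and smooth away from the origin. We claim that, for every mollifier $\eta$,
\begin{equation}\label{eq:Ch}
C(h,\eta):=\sup\big\{\|\Ca^\eta_N[K^h,\theta]\|_1:\ N\ge1,\ \|\theta\|_\infty\le1\big\}<\infty .
\end{equation}

Let $\|\theta\|_\infty\le1$. For $i\le0$ we use
\begin{equation}\label{eq:low}
\|\Cm_i^\eta[b_0,\theta]\|_1\le2\|b_0\|_1\|\nabla\eta_i\|_1\le C2^i .
\end{equation}
For $i\ge1$, the function $\Cm^\eta_i[b_0,\theta]$ is supported in a fixed ball and depends only on the values of $\theta$ in a fixed ball $B$. Taylor's formula and $\dive b_0=0$ give
\[
\Cm_i^\eta[b_0,\theta]=\sum_{l,m}\partial_lb_0^m\ \zeta^{lm}_i\star(\theta\mathbf 1_B)+O(2^{-i}),
\]
where $\zeta^{lm}=\partial_m(x_l\eta)$ and $\zeta_i^{lm}=4^i\zeta^{lm}(2^i\cdot)$. Since $\zeta^{lm}\in C_c^\infty$ has mean zero, $\sum_i|\widehat{\zeta^{lm}}(2^{-i}\xi)|$ is bounded uniformly in $\xi$. By Plancherel's theorem and the Cauchy-Schwarz inequality,
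\begin{equation}\label{eq:high}
\Big\|\sum_{i\in I}\Cm_i^\eta[b_0,\theta]\Big\|_1\le C\qquad\text{for every finite }I\subset\{1,2,\dots\}.
\end{equation}
A change of variables gives
\[
\Cm^\eta_j[b_k,\theta](x)=4^k\,\Cm^\eta_{j-k}[b_0,\theta(2^{-k}\cdot)](2^kx),
\]
and this scaling preserves the $L^1$ norm. So \eqref{eq:low} and \eqref{eq:high} yield
\[
\Big\|\sum_{j=1}^N\Cm_j^\eta[b_k,\theta]\Big\|_1\le C\min\{1,2^{N-k}\}.
\]
The sum over $k\ge0$ is at most $C(N+2)$, which proves \eqref{eq:Ch}.

The estimate can be localized. For fixed $z$, Lemma \ref{lem:DPL} shows that $\Ca^\eta_N[K^h(\cdot-z),\theta]\to0$ in $L^1_{loc}(\R^2\setminus\{z\})$. Hence, for $0\le\phi\in C_c(\R^2)$,
\[
\limsup_{N\to\infty}\int\phi\,|\Ca^\eta_N[K^h(\cdot-z),\theta]|\le C(h,\eta)\|\theta\|_\infty\phi(z).
\]
The integrals are bounded uniformly in $N$ and $z$. Integrating in $z$ and using Fatou's lemma, we get for all $\sigma\in\M$
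\begin{equation}\label{eq:loc}
\limsup_{N\to\infty}\int\phi\,|\Ca^\eta_N[K^h\star\sigma,\theta]|\le C(h,\eta)\|\theta\|_\infty\la|\sigma|,\phi\ra .
\end{equation}

\medskip\noindent\emph{Step 2. The Biot-Savart kernel and anisotropic mollifiers.}\smallskip

Let $\psi\in C_c^\infty(\R^2)$ be the radial function with $\nabla^\perp\psi=(\chi-\chi_{1/2})K$. Then $K^\psi=\chi K$. So $K\star\sigma-K^\psi\star\sigma$ is Lipschitz with constant $C\|\sigma\|$, and its commutators are bounded and tend to zero in $L^1_{loc}$. Fix a radial mollifier $\eta$ and let $C_0=C(\psi,\eta)$. By \eqref{eq:loc},
\begin{equation}\label{eq:iso}
\limsup_{N\to\infty}\int\phi\,|\Ca^\eta_N[K\star\sigma,\theta]|\le C_0\|\theta\|_\infty\la|\sigma|,\phi\ra .
\end{equation}

Given a unit vector $e$ and $\lambda\ge1$, define the linear map $A$ by $Ae=\lambda e$ and $Ae^\perp=e^\perp$. Set
\[
\psi^A=\lambda^{-1}\psi\circ A^{-1},\qquad \eta^A=\lambda^{-1}\eta\circ A^{-1}.
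\]
Then $K^{\psi^A}=\lambda^{-2}AK^\psi\circ A^{-1}$, and therefore
\[
\Ca_N^{\eta^A}[K^{\psi^A},\theta](Ax)=\lambda^{-2}\,\Ca^\eta_N[K^\psi,\theta\circ A](x).
\]
Since $\det A=\lambda$, this gives $C(\psi^A,\eta^A)=C_0/\lambda$.

The function $\psi-\psi^A$ has integral zero on every line parallel to $e$. Hence $\psi-\psi^A=e\cdot\nabla h$ for some $h\in C_c^\infty$. For any $S\in\N$ we can write
\[
K^\psi\star\sigma=K^{\psi^A}\star\sigma+\sum_{l=1}^2K^{\partial_lh}\star(e_l\sigma-S_l)+\sum_{k\ge0}2^{-k}\,\nabla^\perp[h(2^k\cdot)]\star\dive S ,
\]
where $e_l$ and $S_l$ are the components of $e$ and $S$. The last series converges in $W^{1,1}$, because $\|\nabla^2[h(2^k\cdot)]\|_1$ does not depend on $k$. Lemma \ref{lem:DPL} and \eqref{eq:loc} now give
\begin{equation}\label{eq:aniso}
\limsup_{N\to\infty}\int\phi\,|\Ca^{\eta^A}_N[K\star\sigma,\theta]|\le\|\theta\|_\infty\Big\la\frac{C_0}\lambda|\sigma|+C_\lambda|e\sigma-S|,\ \phi\Big\ra .
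\end{equation}
The constant $C_\lambda$ does not depend on $S$. By rotation invariance it does not depend on $e$ either.

\medskip\noindent\emph{Step 3. The defect measure.}\smallskip

Let $\theta$ be a bounded solution of $\partial_t\theta+\dive(u\theta)=0$, weakly* continuous in time. Let $\beta\in C^1(\R)$ and
\[
c_\beta=\|\theta\|_\infty\sup_{|s|\le\|\theta\|_\infty}|\beta'(s)|.
\]
For a mollifier $\tilde\eta$, the function $\theta_N=\frac1N\sum_{j=1}^N\tilde\eta_j\star\theta$ satisfies
\[
\partial_t\beta(\theta_N)+\dive(u\beta(\theta_N))=\beta'(\theta_N)\,\Ca_N^{\tilde\eta}[u_t,\theta_t].
\]
By Steps 1 and 2 the right-hand side is bounded in $L^\infty(0,T;L^1_{loc})$. A subsequence thus converges weakly* to a family of measures $D_t$. Since $\theta_N\to\theta$ in $L^1_{loc}(\R^2)$ at every time, for $\phi\in C_c^\infty$ and $0\le s<t\le T$ we obtain
\begin{equation}\label{eq:D}
\int\phi\,\big(\beta(\theta_t)-\beta(\theta_s)\big)\,dx-\int_s^t\!\!\int\beta(\theta)\,u\cdot\nabla\phi\,dx\,d\tau=\int_s^t\la D_\tau,\phi\ra\,d\tau .
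\end{equation}
This identity shows that $D$ does not depend on $\tilde\eta$. By Fatou's lemma in time, for a.e. $t$ we have
\[
|\la D_t,\phi\ra|\le\sup_{|s|\le\|\theta\|_\infty}|\beta'(s)|\ \limsup_{N\to\infty}\int|\phi|\,|\Ca_N^{\tilde\eta}[u_t,\theta_t]| .
\]
By separability, one null set of times serves for all $\phi\in C_c$ and for countably many mollifiers. We use $\eta$ and the $\eta^A$ with $\lambda\in\mathbb N$ and $e$ in a countable dense set of directions.

Fix a time outside this null set. By \eqref{eq:iso}, $|D_t|\le C_0c_\beta|\om_t|$. Let $S\in\N$, and let $d$, $g$, $v$ be the densities with respect to $|S|$ of the absolutely continuous parts of $|D_t|$, $\om_t$, $S$. Applying \eqref{eq:aniso} to $cS$ for all $c\in\mathbb Q$, we find that $|S|$-almost everywhere
\[
d\le c_\beta\big(C_0\lambda^{-1}|g|+C_\lambda|ge-cv|\big)
\]
for all our choices of $\lambda$, $e$ and $c$. At such a point $x$ we have $|v(x)|=1$. Let $e\to v(x)$ and $c\to g(x)$, and then let $\lambda\to\infty$. This gives $d(x)=0$. Hence $D_t\perp|S|$ for every $S\in\N$, and so $D_t\perp\om_t^r$. We conclude that
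\begin{equation}\label{eq:Du}
|D_t|\le C_0c_\beta|\om_t^u|\le C_0c_\beta|\mu_t|\qquad\text{for a.e. }t.
\end{equation}
The second inequality holds because $f_t\in L^1$ implies $\om_t^u=\mu_t^u$.

\medskip\noindent\emph{Step 4. Parabolic blow-up.}\smallskip

In Steps 4 to 6 we assume \eqref{eq:H}. Fix $t_0<T$ and a point of the plane, which we take to be the origin. Suppose that $\mu\ge0$ near $(0,t_0)$; the other sign is treated in the same way. Let $a=\mu_{t_0}(\{0\})$. For $\tau\in[0,1]$ let $\tilde\mu_{r,\tau}$ be the image of $\mu_{t_0+r^2\tau}$ under $x\mapsto x/r$. We claim that, for every $\tau\in[0,1]$,
\begin{equation}\label{eq:blow}
\tilde\mu_{r,\tau}\wto a\delta_0\quad\text{and}\quad|\tilde\mu_{r,\tau}|\wto a\delta_0\qquad\text{as }r\to0.
\end{equation}

The estimate \eqref{eq:lip} is invariant under this scaling, and by \eqref{eq:small} the contribution of $f$ disappears as $r\to0$. So every sequence $r\to0$ has a subsequence along which $\tilde\mu_{r,\tau}\wto\bar\mu_\tau$ for all $\tau$, with
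\begin{equation}\label{eq:lipbar}
\bar\mu_0=a\delta_0,\qquad|\la\bar\mu_\tau-\bar\mu_0,\phi\ra|\le C\|\nabla^2\phi\|_\infty\quad\text{for }\phi\in C_c^\infty.
\end{equation}
The sign condition gives $\bar\mu_\tau\ge0$ and $|\tilde\mu_{r,\tau}|\wto\bar\mu_\tau$.

Let $w(x)=\min\{|x|,|x|^{-1}\}$. For $\Psi\in C_c^\infty(B_1)$ the kernel $H_\Psi$ is bounded, and $|H_\Psi(x,y)|\le C/|x|$ for $|x|\ge2$. By symmetry,
\begin{equation}\label{eq:Hw}
|H_\Psi(x,y)|\le C(w(x)+w(y))\qquad\text{outside }B_{1/2}\times B_{1/2}.
\end{equation}
For $\Psi=|x|^2\chi$ this holds everywhere, since $K(x-y)\cdot(x-y)=0$. We use \eqref{eq:weak} with $\phi=R^2\Psi(\cdot/(Rr))$ on the interval $(t_0,t_0+r^2\tau)$. Letting $\nu\to0$ and then $r\to0$, and using \eqref{eq:H} and \eqref{eq:small}, we obtain
\[
\int|x|^2\chi_R\,d\bar\mu_\tau\le C\int_0^1\!\!\int w(x/R)\,d\bar\mu_s\,ds ,
\]
with $C$ independent of $R$. The right-hand side tends to zero as $R\to\infty$, by dominated convergence. Thus $\bar\mu_\tau$ is supported at the origin. Its mass is $a$, by \eqref{eq:lipbar} with $\phi=\chi_R$ and $R\to\infty$. This proves \eqref{eq:blow}.

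Let $I_r=(t_0,t_0+r^2)$. For small $\varrho>0$ and any $\eps\in(0,1)$, the weak* continuity of $\mu$ and \eqref{eq:blow} give
\begin{equation}\label{eq:ann}
\lim_{r\to0}\frac1{r^2}\int_{I_r}\la|\mu_t|,\chi_\varrho-\chi_{\eps r}\ra\,dt=\la\mu_{t_0},\chi_\varrho\ra-a=:\xi(\varrho),
\end{equation}
and $\xi(\varrho)\to0$ as $\varrho\to0$.

\medskip\noindent\emph{Step 5. The defect measure has no atoms.}\smallskip

Almost every $t_0$ is a Lebesgue point of $t\mapsto\la D_t,\phi\ra$ for all $\phi\in C_c$ simultaneously. Fix such a time and an arbitrary point, again taken as the origin. The function
\[
W(y)=\int|K(x-y)\cdot\nabla\chi(x)|\,dx
\]
belongs to $C_0(\R^2)$, and $W(0)=0$ because $\chi$ is radial. By \eqref{eq:D},
\[
\Big|\frac1{r^2}\int_{I_r}\la D_t,\chi_{\eps r}\ra\,dt\Big|\le C\eps^2+\frac C{r^2}\int_{I_r}\int W\Big(\frac y{\eps r}\Big)\,d|\om_t|(y)\,dt .
\]
The last term tends to zero as $r\to0$, by \eqref{eq:blow} and \eqref{eq:small}. Together with \eqref{eq:Du} and \eqref{eq:ann}, this yields
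\[
|\la D_{t_0},\chi_\varrho\ra|\le C\eps^2+C\xi(\varrho).
\]
Letting $\eps,\varrho\to0$, we get $D_{t_0}(\{0\})=0$. Combining this with \eqref{eq:Du}, we have in both cases of the definition of $\Sigma_t$
\begin{equation}\label{eq:DS}
|D_t|\le C_0c_\beta\,\Sigma_t\qquad\text{for a.e. }t\in(0,T).
\end{equation}

\medskip\noindent\emph{Step 6. The symmetrized equation.}\smallskip

Let $V(x)$ be the symmetric part of the bounded matrix $\frac12K(x)\otimes x$. For $\phi\in C_c^\infty$,
\[
H_\phi(x,y)=\nabla^2\phi(x):V(x-y)+O(|x-y|).
\]
The functions $\om_t^\nu\,((\chi_\eps V)\star\om_t^\nu)$ are bounded in $L^\infty(0,T;L^1)$. Let $m_t$ be a weak* limit of them along subsequences, first as $\nu\to0$ and then as $\eps\to0$. This is the defect measure of \cite{P}. By \eqref{eq:H} and \eqref{eq:small},
\[
|m_t|\le C\pi_t\le C|\mu_t|,\qquad\pi_t:=\sum_x\mu_t(\{x\})^2\delta_x=\lim_{\eps\to0}\,(\chi_\eps\star|\mu_t|)\,|\mu_t| .
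\]
Since $(1-\chi_\eps(x-y))H_\phi(x,y)$ belongs to $C_0(\R^4)$, we can pass to the limit in \eqref{eq:weak} and obtain
\begin{equation}\label{eq:m}
\la\om_t-\om_s,\phi\ra=\int_s^t\!\!\iint H_\phi\,d\om_\tau\,d\om_\tau\,d\tau+\int_s^t\!\!\int\nabla^2\phi:dm_\tau\,d\tau .
\end{equation}

Let $t_0$ be a Lebesgue point of $\la m_t,\phi\ra$ and $\la\pi_t,\phi\ra$ for all $\phi\in C_c$, and use the notation of Step 4 at an arbitrary point. Given a symmetric matrix $\Xi$, let $\Psi=\frac12(\Xi x\cdot x)\chi$. We apply \eqref{eq:m} on $I_r$ with $\phi=\Psi(\cdot/r)$, and we let $r\to0$.

The left-hand side tends to zero by \eqref{eq:blow} and \eqref{eq:small}. Recall that $H_\Psi$ vanishes on the diagonal. By \eqref{eq:Hw}, \eqref{eq:blow} and \eqref{eq:small}, the first term on the right is bounded in modulus by
\[
o(1)+\frac C{r^2}\int_{I_r}\big(\la\mu_t,\chi_\varrho\ra^2-\la\pi_t,\chi_\varrho^2\ra\big)\,dt .
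\]
The limit of this quantity is at most $C((a+\xi(\varrho))^2-a^2)\le C\xi(\varrho)$. In the second term we use
\[
|(\nabla^2\Psi)(\cdot/r)-\Xi\chi_\varrho|\le C(\chi_\varrho-\chi_{r/2})\qquad(r<\varrho/2)
\]
together with \eqref{eq:ann}. Altogether, $|\Xi:\la m_{t_0},\chi_\varrho\ra|\le C\xi(\varrho)$. Hence $m_{t_0}$ has no atoms. Since $m_t$ is purely atomic for a.e. $t$, we get $m=0$. This proves part (3).

\medskip\noindent\emph{Step 7. Renormalization and strong convergence.}\smallskip

If $f_0$ is bounded, then $f=\theta^k$ for large $k$, by \eqref{eq:trunc}. So \eqref{eq:DS} gives part (1).

Now assume that $\Sigma_t=0$ for a.e. $t$. By \eqref{eq:D} and \eqref{eq:DS}, every $\theta^k$ is renormalized. By \eqref{eq:trunc}, $\theta^k\to f$ in $L^\infty(0,T;L^1)$. For bounded $\beta\in C^1$ it follows that $\beta(\theta^k)\to\beta(f)$ boundedly and locally in measure. Hence $f$ is renormalized.

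Strong convergence follows from conservation of norms, as in \cite{DPL,CCS,NSW}. In \eqref{eq:D} take $\beta(s)=s^2$ and $\phi=\chi_R$, and let $R\to\infty$ with the help of \eqref{eq:Kinf}. We get
\[
\|\theta^k_t\|_2=\|f_0^k\|_2\ge\|\theta_s^{\nu,k}\|_2\qquad\text{for all }s,t\in[0,T].
\]
Thus $\theta^k\in C([0,T];L^2)$. Moreover, whenever $t_\nu\to t$, the weak convergence $\theta^{\nu,k}_{t_\nu}\wto\theta^k_t$ is strong. So $\theta^{\nu,k}\to\theta^k$ in $C([0,T];L^2)$. By boundedness and tightness, the convergence also holds in $C([0,T];L^1\cap L^p)$. Letting $k\to\infty$ in \eqref{eq:trunc} completes the proof of part (2).\qed

\section{Proof of Theorem \ref{teo:main}}
By Theorem \ref{teo:gen}, the main task is to show that $\mu_t$ remains a sum of Dirac masses. Write
\[
\mu^\nu=\sum_ia_i\rho_i,\qquad\rho_i(t)=P^\nu_t\delta_{z_i^0},\qquad Q=\sum_ia_i^2,\qquad L=\tfrac12\log\tfrac1\nu .
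\]
Each $\rho_i(t)$ is a probability density bounded by $C/(\nu t)$. If $p>2$, the fields $K\star f^\nu_t$ are uniformly bounded and uniformly H\"older continuous.

\medskip\noindent\emph{Step 1. Almost maximal enstrophy forces concentration.}\smallskip

Let $X_i(t)=1-8\pi\nu t\|\rho_i(t)\|_2^2$.

\begin{lemma}\label{lem:conc}
We have $X_i\ge0$. For each $\gamma\in(0,1)$ there are $\eps,R>0$, depending only on $\gamma$ and $n$, with the following property. If $X_i(t_*)\le\eps$ for all $i$, then there are $\tau\in[t_*/2,t_*]$ and points $y_i$ such that
\[
\int_{B_{R\sqrt{\nu\tau}}(y_i)}\rho_i(\tau)\,dx\ge1-\gamma\qquad\text{for all }i.
\]
\end{lemma}

\begin{proof}
We follow the computation of \cite{CL} and keep track of the deficit. Rescale space and time so that $t_*=1$ and $4\pi\nu=1$. The heat kernel is then $\bar\rho(t)=t^{-1}e^{-\pi|x|^2/t}$. For $0<t\le1$ set
\[
\frac1q=1-\frac t2,\qquad\alpha=\frac tq,\qquad h^{(i)}=\frac{\rho_i^{q/2}}{\|\rho_i^{q/2}\|_2},\qquad Z_i=\frac{\|\rho_i\|_q}{\|\bar\rho\|_q}.
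\]
For positive times, $\rho_i$ is smooth and positive with Gaussian decay, and the drift is bounded and divergence-free. We may therefore integrate by parts. Since $q'/q^2=1/2$ and $(q-1)/q^2=\alpha/2$, we find
\begin{align*}
\frac d{dt}\log\|\rho_i\|_q&=\frac{q'}{q^2}\int (h^{(i)})^2\log (h^{(i)})^2-\frac{q-1}{\pi q^2}\int|\nabla h^{(i)}|^2\\
&=-\frac12\big(\mathcal D_\alpha(h^{(i)})+2+\log\alpha\big).
\end{align*}
The same identity holds for $\bar\rho$, with $h_\alpha$ in place of $h^{(i)}$, and $\mathcal D_\alpha(h_\alpha)=0$. Hence
\[
(\log Z_i)'=-\tfrac12\mathcal D_\alpha(h^{(i)})\le0.
\]
As $t\to0$ we have $\|\rho_i\|_q\le(C/t)^{t/2}\to1$ and $\|\bar\rho\|_q\to1$. Therefore $Z_i\le1$. Since $Z_i(1)^2=1-X_i(1)$, this proves $X_i\ge0$.

Suppose now that $X_i(1)\le\eps\le1/2$ for all $i$. Then
\[
1-\eps\le Z_i^2\le1\ \text{ on }(0,1],\qquad \int_0^1\mathcal D_\alpha(h^{(i)})\,dt\le2\eps.
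\]
Choose $\tau\in[1/2,1]$ at which $\sum_i\mathcal D_\alpha(h^{(i)})\le4n\eps$. Theorem \ref{teo:LS} and the bound on $Z_i$ give points $y_i$ such that, at time $\tau$,
\[
\|\rho_i-\bar\rho(\cdot-y_i)\|_q^q\le\|\rho_i^q-\bar\rho^{\,q}(\cdot-y_i)\|_1\le C\sqrt{n\eps}.
\]
Here $4/3\le q\le2$. Take a ball that carries at least $1-\gamma/2$ of the mass of $\bar\rho(\tau)$ for every $\tau\in[1/2,1]$, and then take $\eps$ small. H\"older's inequality on the translates of this ball concludes the proof.
\end{proof}

\medskip\noindent\emph{Step 2. Separation at early times.}\smallskip

This step is needed only for $n\ge2$, so here $p>2$. Choose $d>0$ so that the balls $B_{4d}(z_i^0)$ are disjoint. We claim that, for every $\gamma\in(0,1)$,
\begin{equation}\label{eq:sep}
\lim_{\nu\to0}\ \sup_{0<t\le\nu^\gamma}\int_{|x-z_i^0|\ge d}\rho_i(t)\,dx=0 .
\end{equation}
We use high moments, as is customary in confinement problems \cite{ISG}. Let $\zeta_i$ be smooth, equal to $|x-z_i^0|^2$ on $B_d(z_i^0)$, positive elsewhere, and constant outside $B_{2d}(z_i^0)$. Fix an integer $k>2/\gamma$, and set
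\[
\phi_i=\zeta_i^k,\qquad Y=\sum_i\int\phi_i\rho_i\,dx.
\]
Then $Y(0+)=0$. Since $\zeta_i$ is comparable to $\min\{|x-z_i^0|,1\}^2$,
\[
|\nabla\phi_i|+|\nabla^2\phi_i|\le C\zeta_i^{k-1},\qquad|H_{\phi_i}(x,y)|\le C\big(\zeta_i^{k-1}(x)+\zeta_i^{k-1}(y)\big).
\]
For $j\ne i$, the mass of $\rho_j$ in $B_{3d}(z_i^0)$ is at most $CY$. By \eqref{eq:Kinf}, it follows that $|K\star\rho_j|\le C+C\sqrt{Y/(\nu t)}$ on $B_{2d}(z_i^0)$. We have
\[
\frac d{dt}\int\phi_i\rho_i=a_i\iint H_{\phi_i}\rho_i\rho_i+\int\rho_i\,\nabla\phi_i\cdot K\star\Big(f^\nu+\sum_{j\ne i}a_j\rho_j\Big)+\nu\int\rho_i\Delta\phi_i .
\]
By Jensen's inequality,
\[
Y'\le CY^{1-1/k}\big(1+\sqrt{Y/(\nu t)}\big).
\]
As long as $Y\le\nu$ and $t\le1$, this gives $(Y^{1/k})'\le Ct^{-1/2}$ and hence $Y\le Ct^{k/2}$. For small $\nu$ we have $C\nu^{\gamma k/2}<\nu$. By continuity, $Y\le\nu$ on all of $(0,\nu^\gamma]$, and \eqref{eq:sep} follows.

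\medskip\noindent\emph{Step 3. A truncated energy.}\smallskip

For $s>0$ define
\[
g_s(x)=\frac{e^{-|x|^2/(4s)}}{4\pi s},\qquad G_s=2\pi\int_0^sg_{s'}\,ds',\qquad E_s(t)=\int\om_t^\nu\,(G_s\star\om_t^\nu)\,dx .
\]
Then $G_s\ge0$ and $|G_s(x)-\log_+(\sqrt s/|x|)|\le C$. Since $\widehat{g_s}\ge0$, the quantity $E_s(t)$ is nondecreasing in $s$. Moreover,
\[
\Delta G_s=2\pi(g_s-\delta_0),\qquad \nabla^\perp G_s=2\pi(K\star g_s-K).
\]
Put $v=K\star g_s\star\om^\nu$, so that $\|\nabla v\|_\infty\le C/s$. Because $(u^\nu)^\perp\cdot u^\nu=0$, the contribution of the transport term to $dE_s/dt$ is
\[
4\pi\int\om^\nu\,(u^\nu)^\perp\cdot v=2\pi\iint K^\perp(x-y)\cdot(v(x)-v(y))\,\om^\nu(x)\om^\nu(y)=O(1/s).
\]
Thus, for any positive $C^1$ function $s=s(t)$ and $t>0$,
\begin{equation}\label{eq:en}
\frac d{dt}E_{s(t)}(t)=-4\pi\nu\|\om^\nu_t\|_2^2+\frac{\dot s}{2s}\iint e^{-|x-y|^2/(4s)}\om_t^\nu(x)\om_t^\nu(y)+O(1/s).
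\end{equation}

We also need an upper bound. Let $\ell=\sqrt{\nu t}\le r\le\sqrt s$. Then
\[
G_s(x)\le C+\log_+\frac\ell{|x|}+\mathbf 1_{|x|\le r}\log\frac r\ell+\log\frac{\sqrt s}r .
\]
If $h_1$ and $h_2$ are any of the functions $\om_t^\nu$, $f_t^\nu$, $\rho_i(t)$, then \eqref{eq:P} gives
\begin{equation}\label{eq:up}
\int|h_1|\,(G_s\star|h_2|)\le\log\frac r\ell\iint_{|x-y|\le r}|h_1(x)||h_2(y)|+C\Big(1+\log\frac{\sqrt s}r\Big).
\end{equation}

\medskip\noindent\emph{Step 4. The energy of the cores is retained.}\smallskip

We prove that
\begin{equation}\label{eq:key}
\liminf_{\nu\to0}\frac{E_1(t)}L\ge Q\qquad\text{for every }t>0 .
\end{equation}
Fix $\gamma\in(0,1)$. For $0<t\le\nu^\gamma$ take $s=Lt$, and set $\mathcal E(t)=E_{Lt}(t)$. Below, $o(1)$ and $o(L)$ refer to $\nu\to0$ and are uniform in $t\in(0,\nu^\gamma]$. Note that $s=o(1)$ and $\log(\sqrt s/\ell)=L+o(L)$.

By \eqref{eq:up} with $r=\sqrt s$, together with \eqref{eq:small} and \eqref{eq:sep},
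\begin{equation}\label{eq:diag}
\mathcal E(t)=\sum_ia_i^2\int\rho_i\,(G_s\star\rho_i)+o(L),\qquad|\mathcal E(t)|\le CL .
\end{equation}
By \eqref{eq:small2}, \eqref{eq:sep} and $\|\rho_i\|_\infty\le C/(\nu t)$,
\[
8\pi\nu t\|\om_t^\nu\|_2^2=\sum_ia_i^2(1-X_i(t))+o(1).
\]
Next apply \eqref{eq:lip} on $[0,t]$ with $\phi=4\pi s\,g_s\star(\om_t^\nu+\om_0^\nu)$, whose Hessian is $O(1/s)$. Using \eqref{eq:small} at time zero, we get
\begin{align*}
\iint e^{-|x-y|^2/(4s)}\om_t^\nu(x)\om_t^\nu(y)&=\iint e^{-|x-y|^2/(4s)}\,d\om_0^\nu\,d\om_0^\nu+O(t/s)\\
&=Q+o(1).
\end{align*}
So the leading terms in \eqref{eq:en} cancel, and
\begin{equation}\label{eq:mono}
t\,\mathcal E'(t)=\frac12\sum_ia_i^2X_i(t)+o(1).
\end{equation}

Let $J\ge1$. Integrate \eqref{eq:mono} against $dt/t$ over $[\nu^{J+1},\nu]$, an interval of measure $2JL$. Since $|\mathcal E|\le CL$, there is a time $t_*$ in this interval with
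\[
\sum_ia_i^2X_i(t_*)\le \frac CJ+o(1),
\]
where $C$ does not depend on $J$. Fix $J$ so large that Lemma \ref{lem:conc} applies at $t_*$ for all small $\nu$. At the time $\tau\in[\nu^{J+1}/2,\nu]$ provided by the lemma, \eqref{eq:diag} and the lower bounds on $G_s$ give
\[
\mathcal E(\tau)\ge(1-\gamma)^2QL-o(L).
\]
Now integrate \eqref{eq:mono} from $\tau$ to $\nu^\gamma$. Since $X_i\ge0$ and $\log(\nu^\gamma/\tau)\le CJL$, we obtain
\[
E_1(\nu^\gamma)\ge\mathcal E(\nu^\gamma)\ge(1-\gamma)^2QL-o(L).
\]

For later times we use \eqref{eq:en} with $s=1$. By \eqref{eq:P}, $E_1'(t)\ge-C/t-C$, with $C$ independent of $\gamma$. Hence, for fixed $t>0$,
\[
\liminf_{\nu\to0}\frac{E_1(t)}L\ge(1-\gamma)^2Q-C\gamma .
\]
Letting $\gamma\to0$ proves \eqref{eq:key}.

Fix $t>0$. Let $\Lambda$ be any limit point of $|\mu_t^\nu|$, viewed as measures on the compact space $\R^2\cup\{\infty\}$. Its total mass is at most $\sum_i|a_i|$. By \eqref{eq:key} and \eqref{eq:up} with $s=1$,
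\[
\liminf_{\nu\to0}\iint_{|x-y|\le r}|\om_t^\nu(x)||\om_t^\nu(y)|\ge Q\qquad\text{for all }r\in(0,1).
\]
By \eqref{eq:small}, the terms containing $f^\nu$ vanish as $r\to0$, uniformly in $\nu$. The closed sets $\{|x-y|\le r\}\cup\{(\infty,\infty)\}$ decrease to the diagonal. Therefore
\begin{equation}\label{eq:atoms}
\sum_{x\in\R^2\cup\{\infty\}}\Lambda(\{x\})^2\ge\sum_ia_i^2 .
\end{equation}

\medskip\noindent\emph{Step 5. Persistence of the vortices.}\smallskip

Let $n=1$. Since $\Lambda$ has mass at most $|a_1|$, \eqref{eq:atoms} forces it to be a single atom of mass $|a_1|$. This atom is not at infinity, because $|\mu_t|\le\Lambda$ and $\mu_t(\R^2)=a_1$ by Lemma \ref{lem:comp}. Hence $\mu_t=a_1\delta_{z_1(t)}$ for all $t$. The curve $z_1$ is continuous because $\mu$ is weakly* continuous. We set $T^*=\infty$.

Now let $n\ge2$. We must also exclude an exchange of mass between the vortices. We use the identity
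\begin{equation}\label{eq:mu}
\frac d{dt}\la\mu_t^\nu,\phi\ra=\iint H_\phi\,\mu_t^\nu(x)\mu_t^\nu(y)+\la\mu_t^\nu,(K\star f_t^\nu)\cdot\nabla\phi+\nu\Delta\phi\ra .
\end{equation}
Suppose that $\mu_{t_0}=\sum_ia_i\delta_{y_i}$, with distinct $y_i$, at some time $t_0\ge0$. Choose $d>0$ so that the balls $U_i=B_{4d}(y_i)$ are disjoint, and set
\[
F=\R^2\setminus\bigcup_iB_{2d}(y_i),\qquad\Theta(t)=\sum_i\big|\la\mu_t,\chi_{4d}(\cdot-y_i)\ra-a_i\big| .
\]
The function $\Theta$ is continuous and $\Theta(t_0)=0$. The gradients of these cut-offs are supported in $F$, and $K\star f^\nu$ is uniformly bounded. So \eqref{eq:mu} and Fatou's lemma give
\begin{equation}\label{eq:Theta}
\Theta(t)\le C\int_{t_0}^t\limsup_{\nu\to0}\int_F|\mu_s^\nu|\,dx\,ds .
\end{equation}

Let $t>t_0$, and let $\Lambda$ be as in Step 4. Recall that $\Lambda\ge|\mu_t|$ and that its mass is at most $\sum_i|a_i|$. It follows that $\Lambda(U_i)\le|a_i|+\Theta$, and that the mass of $\Lambda$ outside $\bigcup_iU_i$ is at most $\Theta$. Let $b_i$ be the largest mass of a point of $U_i$. By \eqref{eq:atoms},
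\[
\sum_ia_i^2\le\sum_ib_i(|a_i|+\Theta)+\Theta^2 .
\]
Thus $\sum_i|a_i|(|a_i|-b_i)\le C\Theta$. Since also $b_i\le|a_i|+\Theta$, we get $b_i\ge|a_i|-C\Theta$ for each $i$. Hence $\Lambda$ has mass at most $C\Theta$ outside $n$ points, one in each $U_i$.

For $t$ close to $t_0$, weak* continuity gives
\[
\Lambda(B_d(y_i))\ge|\la\mu_t,\chi_d(\cdot-y_i)\ra|\ge|a_i|/2>C\Theta(t).
\]
So the $i$-th point lies in $B_d(y_i)$, and $\Lambda(F\cup\{\infty\})\le C\Theta(t)$. This set is closed and $\Lambda$ is an arbitrary limit point. Therefore
\[
\limsup_{\nu\to0}\int_F|\mu_t^\nu|\,dx\le C\Theta(t).
\]
By \eqref{eq:Theta} and Gronwall's lemma, $\Theta=0$ on an interval $[t_0,t_1]$ with $t_1>t_0$. On this interval $\mu_t=\sum_ia_i\delta_{z_i(t)}$, with continuous $z_i(t)\in B_d(y_i)$.

Starting from $t_0=0$, let $[0,T^*)$ be the maximal interval on which this representation holds with continuous and distinct $z_i$.

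\medskip\noindent\emph{Step 6. Conclusion.}\smallskip

For $t<T^*$ we have $\|\mu_t^\nu\|\le\sum_i|a_i|=\|\mu_t\|$. Hence $\mu^\nu_t\to\mu_t$ and $|\mu_t^\nu|\to|\mu_t|$ against all bounded continuous functions. In particular, \eqref{eq:H} holds on $[0,T)$ for every $T<T^*$. Since $\om_t^u=\mu_t^u$ is purely atomic, $\Sigma_t=0$. Theorem \ref{teo:gen} now gives part (2) and \eqref{eq:sym}.

Let $p>2$. By weak convergence and equicontinuity, $K\star f^\nu_t\to K\star f_t$ locally uniformly, and the limit is continuous in $(x,t)$. Fix $t_0<T^*$. In \eqref{eq:mu} take $\phi\in C_c^\infty$ equal to a coordinate function near $z_i(t_0)$ and to zero near the other vortices. For $t$ near $t_0$, the bounded kernel $H_\phi$ is continuous near the support of $|\mu_t|\otimes|\mu_t|$. We can therefore pass to the limit, and we obtain \eqref{eq:ode} in integral form. Its right-hand side is continuous, so $z_i\in C^1$.

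Finally, suppose that $T^*<\infty$ and that the mutual distances stay bounded below. By \eqref{eq:ode}, the curves are Lipschitz and have distinct limits at $T^*$. By weak* continuity, Step 5 applies with $t_0=T^*$. This contradicts maximality and completes the proof.\qed

\begin{thebibliography}{99}
\bibitem{LM} C. Lacave, E. Miot, \emph{Uniqueness for the vortex-wave system when the vorticity is constant near the point vortex}, SIAM J. Math. Anal. 41 (2009).
\end{thebibliography}

\end{document}
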